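# Finite type invariants do not classify 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that non-homeomorphic closed 3-manifolds can be $Y_k$-equivalent for every $k$. No Goussarov–Habiro finite type invariant, with values in any abelian group, then distinguishes them. The lens spaces $L(65,8)$ and $L(65,18)$ are an example. This follows from a local–global principle: two rational homology spheres are $Y_k$-equivalent for all $k$ if and only if they are "congruent" modulo every prime power and have the same Casson–Walker invariant. We classify lens spaces up to this relation, and show that finite type invariants detect neither the fundamental group nor the L-space property.

## 1. Introduction

Manifolds are compact, connected and oriented. "QHS" means rational homology 3-sphere. Following Goussarov [Go] and Habiro [Ha], an invariant $v$ with values in an abelian group has *finite type, of degree at most $d$*, if
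$$\sum_{\Gamma'\subset\Gamma}(-1)^{|\Gamma'|}\,v(M_{\Gamma'})=0$$
for every set $\Gamma$ of $d+1$ disjoint Y-graphs in a manifold $M$. Surgery on tree claspers with $k$ nodes generates *$Y_k$-equivalence*, which preserves all invariants of degree less than $k$. Two manifolds are *$Y_\infty$-equivalent* if they are $Y_k$-equivalent for all $k$.

Garoufalidis [Ga] bounded the number of these invariants in each degree, for arbitrary closed 3-manifolds. The underlying question is how much they see when taken together. The conjecture that $Y_\infty$-equivalence separates 3-manifolds is recorded in [HM, §5.3]. We disprove it.

### Previous results

- Closed manifolds are classified up to $Y_1$-equivalence by Matveev [Mt], and up to $Y_2$-equivalence by Massuyeau [M1].
- Having the same finite type invariants is equivalent to $Y_\infty$-equivalence for integral homology spheres [Go, Ha] and for homology cylinders [M2].
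- The LMO invariant is universal among *rational-valued* finite type invariants of QHSs with a given linking form [Ga, Theorem 2]. Bar-Natan and Lawrence [BL] showed that it does not distinguish $L(25,4)$ from $L(25,9)$.

The last example does not settle the conjecture, because torsion-valued invariants carry more information. Indeed, by Theorem C below they distinguish $L(25,4)$ from $L(25,9)$.

### New results

Let $N>1$ be a power of a prime $p$. For a group $G$, let $I\subset\mathbb F_p[G]$ be the augmentation ideal and put
$$D_N(G)=\{g\in G: g-1\in I^N\}.$$
Let $\mathrm{PB}_m$ be the framed pure braid group on $m$ strands.

**Definition.** An *$N$-move* on a framed link in $S^3$ inserts an element of $D_N(\mathrm{PB}_m)$ into $m$ parallel strands. The number $m$ and the orientations of the strands are arbitrary. Closed manifolds are *congruent modulo $N$*, written $M\equiv_N M'$, if they have surgery links related by a sequence of $N$-moves.

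Let $\lambda$ denote the Casson–Walker invariant.

**Theorem A (local–global principle).** *For QHSs $M$ and $M'$ the following are equivalent.*

*(a) $M$ and $M'$ are $Y_\infty$-equivalent.*

*(b) No finite type invariant, with values in any abelian group, distinguishes them.*

*(c) $\lambda(M)=\lambda(M')$, and $M\equiv_N M'$ for every prime power $N$.*

The congruences in (c) may hold for different reasons at different primes. The next theorem supplies such congruences.

**Theorem B.** *Cutting a closed manifold along a separating torus and regluing by a matrix $\gamma\in \mathrm{SL}_2(\mathbb Z)$ with $\gamma\equiv1\pmod N$ preserves its congruence class modulo $N$.*

Write $s(a,n)$ for the Dedekind sum.

**Theorem C.** *The lens spaces $L(n,a)$ and $L(n,b)$ are $Y_\infty$-equivalent if and only if $s(a,n)=s(b,n)$ and, for each prime power $p^e$ dividing $n$,*
$$b\equiv a\quad\text{or}\quad b\equiv a^{-1}\pmod{p^e}.$$

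For example, let $n$ be a product of $t$ distinct primes congruent to $1$ modulo $4$. The $2^t$ solutions of $a^2\equiv-1\pmod n$ all have $s(a,n)=0$. They give $2^{t-1}$ lens spaces that are $Y_\infty$-equivalent and pairwise non-homeomorphic, even without orientations. For $n=65$ these are $L(65,8)$ and $L(65,18)$, a pair familiar from the study of $SU(2)$ quantum invariants [Je].

**Theorem D.** *(i) There are arbitrarily large families of $Y_\infty$-equivalent aspherical QHSs with pairwise non-isomorphic fundamental groups.*

*(ii) There is an L-space that is $Y_\infty$-equivalent to a non-L-space. The second manifold has a coorientable taut foliation and a left-orderable fundamental group, and the first has neither.*

Connected sums give counterexamples with any first Betti number. We do not settle the separation problem for integral homology spheres, for homology cylinders (see [FMS]), or for hyperbolic manifolds.

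Theorem B is modelled on the congruence property of modular categories [NS]. Lemma 6.2 is an analogue for QHSs of Pitsch's description of integral homology spheres [Pi]. Our use of dimension subgroups follows [M2].

## 2. Background

We write $\gamma_k$ for the lower central series. We use the following known facts.

**(F1)** [GGP, Ha, Mt, M2] A Y-surgery reglues a genus 3 handlebody by a Torelli diffeomorphism, and it induces a canonical isometry of linking forms. Every integral homology sphere is $Y_1$-equivalent to $S^3$. An invariant of degree at most $d$ kills the alternating sum over any family of disjoint tree claspers with more than $d$ nodes in total. Two manifolds are $Y_k$-equivalent exactly when they differ by regluing a handlebody by an element of $\gamma_k$ of the Torelli group. Products of finite type invariants have finite type, and the degree bounds add.

**(F2)** [Go, Ha]; see [M2, §3]. Let $S$ be a surface with at most one boundary component. Let $\mathcal C(S)$ be the monoid of homology cylinders, that is, cobordisms obtained from $S\times[0,1]$ by Y-surgeries. It contains the mapping cylinders of Torelli elements. The quotient $\mathcal C(S)/Y_k$ is a finitely generated nilpotent group. An alternating sum over $r$ Y-graphs is an integral combination of products
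$$(x_1-y_1)\cdots(x_l-y_l),$$
where $x_i$ is $Y_{k_i}$-equivalent to $y_i$, $k_i\ge1$, and $\sum k_i=r$.

**(F3)** [Ha, §5 and Proposition 6.10] A $C_i$-move is surgery on a tree clasper with $i-1$ nodes whose leaves are meridians of a link. Unframed string links modulo $C_q$-moves form a group $G$. The subgroups $G_i$ of $C_i$-trivial elements satisfy $[G_i,G_j]\subset G_{i+j}$, and $G_2$ is the kernel of the linking numbers. The last statement of (F2) holds with crossing changes and $C_{k_i}$-equivalence in place of Y-graphs and $Y_{k_i}$-equivalence. For links, $C_k$-equivalence is generated by inserting elements of $\gamma_k$ of pure braid groups [Ha, §5.3].

**(F4)** [Wa, L1, L2] Normalize $\lambda$ to extend Casson's invariant. It has degree 2, is additive under connected sum, and changes sign with the orientation. Also $12|H_1(M)|\lambda(M)\in\mathbb Z$ and $\lambda(L(n,a))=-s(a,n)/2$.

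Fix a finite abelian group $H$ with a nonsingular linking form. A *marking* of a QHS $X$ is an isometry $H\to H_1(X)$. By (F1), finite type invariants of marked QHSs make sense. For marked QHSs, write
$$X\sim_{p,d}X'$$
if all such invariants with values in $\mathbb F_p$ and degree at most $d$ agree on them.

For an integral homology sphere $\Sigma$ and $t\in\mathbb Z$, let $\Sigma^t$ be the connected sum of $|t|$ copies of $\Sigma$, with reversed orientation if $t<0$. Let $q>d$ be a power of $p$. With connected sum as product, $\Sigma^q-S^3=(\Sigma-S^3)^q$ over $\mathbb F_p$. By (F1) this is a combination of alternating sums over $q$ Y-graphs. Hence
$$X\#\Sigma^q\sim_{p,d}X. \tag{1}$$
Taking the connected sum with $\Sigma^{q-1}$ then gives a cancellation law:
$$X\#\Sigma\sim_{p,d}X'\#\Sigma\quad\Longrightarrow\quad X\sim_{p,d}X'. \tag{2}$$

## 3. Congruence and tori

The subgroup $D_N(G)$ is preserved by all homomorphisms, and it contains $\gamma_NG$ and all $N$th powers. If $G$ is finitely generated, then $G/D_N(G)$ is a finite $p$-group.

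Since $D_N(\mathbb Z)=N\mathbb Z$, an $N$-move preserves the linking matrix modulo $N$. Conversely, inserting $N$th powers of clasps and framing twists realizes every symmetric change of the matrix by multiples of $N$.

The cylinder in which a move takes place can be shrunk to a thin neighbourhood of a tree with endpoints on the link. By general position, it can therefore be made disjoint from a given band or from another such cylinder.

**Lemma 3.1.** *Congruence modulo $N$ is an equivalence relation.*

*Proof.* Only transitivity needs proof. By Kirby's theorem, two surgery links for the same manifold are related by handle slides after adding split $\pm1$-framed unknots. Adding such unknots commutes with $N$-moves.

Suppose $L$ and $L'$ differ by one $N$-move, and consider a handle slide on $L'$. Make its band disjoint from the cylinder of the move, and perform the same slide on $L$. The results differ by the image of the inserted braid under a strand-doubling homomorphism $\mathrm{PB}_m\to\mathrm{PB}_{m'}$. This is again an $N$-move. So Kirby moves can be carried past any sequence of $N$-moves, which proves transitivity. ∎

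Let $\Delta=\mathrm{SL}_2(\mathbb Z)$, with principal congruence subgroup $\Delta(N)$. Let $T_v$ be the Dehn twist along a primitive vector $v$, and put $T=T_{(1,0)}$.

**Lemma 3.2.** *$\Delta(N)$ is normally generated in $\Delta$ by $T^N$ and the elements $T_{v'}T_v^{-1}$ with $v'\equiv v\pmod N$.*

*Proof.* Twists generate $\Delta$, and $[\gamma,T_v]=T_{\gamma v}T_v^{-1}$. So it suffices to show that $T^N$ generates $C=\Delta(N)/[\Delta(N),\Delta]$. The five-term exact sequence reads
$$H_2(\mathrm{SL}_2(\mathbb Z/N))\to C\to\mathbb Z/12\to\mathbb Z/\gcd(N,12)\to0,$$
where $T$ generates $H_1(\Delta)=\mathbb Z/12$. By Beyl [Be], the left-hand group is $\mathbb Z/2$ if $4\mid N$ and is zero otherwise. This settles the case $4\nmid N$.

If $N=2^j\ge4$, then $|C|$ divides $6$, and $T^N$ has order $3$ in $\mathbb Z/12$. Consider the homomorphism
$$\Delta(N)\to\mathbb F_2,\qquad 1+NX\mapsto X_{11}+X_{12}+X_{21}.$$
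This linear form equals $1$ on the three nonzero nilpotent elements of $\mathfrak{sl}_2(\mathbb F_2)$, which form a basis. So the homomorphism is invariant under conjugation and factors through $C$. It is nonzero on $T^N$. Thus $T^N$ has order $6$ in $C$. ∎

**Proof of Theorem B.** Let $\Theta$ be the set of $\gamma\in\Delta$ such that $X\cup_\gamma Y\equiv_N X\cup Y$ for all manifolds $X,Y$ with parametrized torus boundary. By Lemma 3.1 it is a subgroup. It is normal because the parametrizations are arbitrary. We check that it contains the elements in Lemma 3.2.

Write $S^3=V_1\cup(T^2\times[0,1])\cup V_2$ in the standard way. By the relative Lickorish–Wallace theorem, $X$ and $Y$, with their parametrizations, are obtained from the solid tori $V_1$ and $V_2$ by surgery on a framed link $K\subset V_1\cup V_2$. Let $c_v\subset T^2\times\{1/2\}$ be the curve of class $v$, with the torus framing. Regluing by $T_v$ amounts to adding $c_v$ to $K$, with its framing changed by one unit of fixed sign.

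Adding $c_v$ together with a $0$-framed meridian of $c_v$ does not change the manifold. Changing the framing of that meridian to $N$ is an $N$-move, and it produces the regluing $T_v^{\pm N}$. Hence $T^N\in\Theta$.

*Claim. Suppose that $p\nmid m$, that $l$ and $l'$ are prime to $m$, and that $l\equiv l'\pmod N$. Then $K\cup c_{(m,l)}$ and $K\cup c_{(m,l')}$ differ by an $N$-move.*

We may assume $m>0$. Write $T^2\times[0,1]=S^1\times\mathsf A$, where the annulus $\mathsf A$ extends a meridian disc of $V_1$. Let $B$ be the framed $m$-strand braid group of $\mathsf A$, and let $B_0$ be its pure subgroup.

Let $\delta\in B$ be the rotation through $2\pi/m$ of $m$ equally spaced, radially framed points. The closure of $\delta^l$ is $c_{(m,l)}$. The full rotation $z=\delta^m$ is pure and central.

Work in $B/D_N(B_0)$. This finite group has a normal $p$-subgroup $\bar B_0$, and the quotient is the symmetric group $S_m$. Here $z^N=1$. Choose $a$ with $am\equiv1\pmod N$ and put $\delta_0=\delta z^{-a}$. Then
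$$\delta_0^m=1,\qquad \delta^l=\delta_0^l\,z^{al},\qquad\delta^{l'}=\delta_0^{l'}z^{al}.$$

Both $\delta_0^l$ and $\delta_0^{l'}$ have order $m$ and map to $m$-cycles. After conjugating one of them, they have the same image in $S_m$. They then generate two complements to $\bar B_0$ in the same subgroup. Since $p\nmid m$, the Schur–Zassenhaus theorem shows that these complements are conjugate by an element of $\bar B_0$. This conjugation matches the two generators, because they have the same image in $S_m$.

Thus, in $B$, we have $\delta^{l'}=x\delta^lx^{-1}\beta$ with $\beta\in D_N(B_0)$. Conjugation does not change the closure in $S^1\times\mathsf A$. Adjoining the strands of $K$ that cross the meridian disc gives a homomorphism $B_0\to\mathrm{PB}_{m'}$, so inserting $\beta$ is an $N$-move. This proves the claim.

Using $V_2$, the claim also holds with the two coordinates exchanged. Now let $v'\equiv v\pmod N$. Since $\Theta$ is normal, we may assume $v=(1,1)$. Write $v'=(a,b)$. The claim applies to both steps of
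$$(1,1)\to(1,b)\to(a,b).$$
Hence $T_{v'}T_v^{-1}\in\Theta$, and so $\Delta(N)\subset\Theta$. ∎

Primitive vectors that are congruent modulo $N$ lie in the same $\Delta(N)$-orbit. Since $L(n,a)=L(n,a+n)$, we obtain the following.

**Corollary 3.3.** *Dehn fillings along primitive vectors that are congruent modulo $N$ give manifolds congruent modulo $N$. In particular, $L(n,a)\equiv_NL(n,b)$ whenever $a\equiv b\pmod{\gcd(n,N)}$.*

## 4. Congruence controls invariants modulo $p$

An $N$-move can change the homology of the surgered manifold, whereas Y-surgery cannot. We will restore the linking matrix by handle slides that are invisible modulo $p$.

Links are now ordered and oriented. A sequence of handle slides with matrix $P$ changes the linking matrix $A$ to $PAP^T$, and induces the map $P$ on $H_1=\operatorname{coker}A$.

Fix $d\ge1$ and a power $q>2d$ of $p$. Let $\mathcal S$ be the monoid of framed $n$-string links. Let $J_r\subset\mathbb F_p\mathcal S$ be spanned by the alternating sums over $r$ disjoint modifications, each a crossing change or a unit framing change. The class of such a sum in $J_r/J_{r+1}$ is determined, with the usual signs, by its chord diagram, in which framing changes are recorded as dots. In particular,
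$$W=\mathbb F_p\mathcal S/J_q$$
is finite.

**Lemma 4.1.**

*(i) If $N\ge q$, an $N$-move preserves the class of a string link in $W$.*

*(ii) Let $n\ge3$, and let $P\in\mathrm{SL}_n(\mathbb Z)$ satisfy $P\equiv1\pmod{q^2}$. Every $\sigma\in\mathcal S$ is equal in $W$ to a string link whose closure is obtained from that of $\sigma$ by handle slides with matrix $P$.*

*(iii) Suppose $\sigma$ and $\sigma'$ are equal in $W$ and have the same nonsingular linking matrix. Then the surgeries on their closures, marked by the meridians, are related by $\sim_{p,d}$.*

*Proof.* (i) The ideal $I^N\subset\mathbb F_p[\mathrm{PB}_m]$ is spanned by products $x_0(g_1-1)x_1\cdots(g_N-1)x_N$ with standard generators $g_i$. Each $g_i$ differs from $1$ by one crossing change or one framing change.

(ii) For $i\ne j$, slide the $i$th component of the closure over the $j$th, with either sign, using a fixed band among the closing arcs. Cut the result open along a fixed disc in that region. This defines maps $e_{ij}^\pm:\mathcal S\to\mathcal S$. Each doubles the $j$th strand and inserts the result into a fixed tangle, so it preserves every $J_r$.

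On a chord diagram, $e=e_{ij}^\pm$ gives a signed sum over the ways of leaving each endpoint on strand $j$ or moving it to strand $i$. Count a dot as two endpoints: a dot on $j$ may stay, move to $i$, or become a chord from $i$ to $j$. The term in which nothing moves is the original diagram. All other terms have fewer endpoints on strand $j$. Therefore
$$(e-1)^{2r+1}J_r\subset J_{r+1}.$$
Since $\sum_{r<q}(2r+1)=q^2$, we get $e^{q^2}-1=(e-1)^{q^2}=0$ on $W$.

Consider the monoid generated by these operations in $\mathrm{SL}_n(\mathbb Z)\times\mathrm{GL}(W)$. It projects onto the first factor and the second factor is finite, so it is a group. The matrices $P$ for which it contains $(P,1)$ thus form a normal subgroup containing the $q^2$th powers of the elementary matrices. By Mennicke's theorem [Me], these powers normally generate the principal congruence subgroup of level $q^2$.

(iii) Use the group $G$ of (F3), and put $\tau=\sigma^{-1}\sigma'\in G$. By (F3), $\tau-1$ lies in the ideal of $\mathbb F_p[G]$ spanned by the products $(g_1-1)\cdots(g_l-1)$ with $g_s\in G_{i_s}$ and $\sum i_s\ge q$. The Jennings–Lazard theorem, in the form proved in [M2, §4], then gives
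$$\tau\in\prod_{ip^j\ge q}G_i^{p^j}=G^qK,\qquad\text{where }K=\prod_{i\ge2,\ ip^j\ge q}G_i^{p^j}.$$
Here $G_i^{t}$ denotes the subgroup generated by $t$th powers.

The Hall–Petrescu formula states that $x^qy^q=(xy)^q\prod_{i=2}^qc_i^{\binom qi}$ with $c_i\in G_i$. The $p$-part of $\binom qi$ is at least $q/i$. So $x\mapsto x^q$ is a homomorphism modulo $K$, and $\tau\in x^qK$ for some $x$. The linking numbers of $\tau$ vanish, hence so do those of $x$. Thus $x\in G_2$ and $\tau\in K$.

Let $v$ be an $\mathbb F_p$-valued invariant of degree at most $d$. For $x\in G_2$, let $f(x)$ be its value on the surgery on the closure of $\sigma x$, framed to have the given linking matrix. This is well defined, because a $C_q$-move induces a $Y_{q-1}$-surgery and $q-1>d$. Extend $f$ linearly.

Take $y\in G_i$ with $i\ge2$ and $ip^j\ge q$. Then
$$f(xy^{p^j})-f(x)=f\big(x(y-1)^{p^j}\big).$$
The argument on the right is a combination of alternating sums over $p^j$ disjoint trees, each with $i-1$ nodes. Since $(i-1)p^j\ge q/2>d$, the right side vanishes by (F1). So $f$ is constant on $K$, and $f(\tau)=f(1)$. ∎

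**Proposition 4.2.** *Let $q>\max(2d,h)$ and $N\ge q^5$ be powers of $p$. Let $L,L'$ be related by $N$-moves, with linking matrices $A,A'$ satisfying $|\det A|=|\det A'|=h$. Let $M,M'$ be the surgered manifolds.*

*(i) Matching meridians gives an isometry $\iota$ from the $p$-primary part of $H_1(M)$ to that of $H_1(M')$.*

*(ii) If $A$ and $A'$ have the same signature, then $M\sim_{p,d}M'$ for any markings whose $p$-primary parts correspond under $\iota$.*

The bound on $N$ does not depend on the number of components.

*Proof.* (i) Both $p$-primary parts are identified with $\mathbb Z^n/(A\mathbb Z^n+N\mathbb Z^n)$. This defines $\iota$.

The matrix $X=(A-A')A'^{-1}$ has entries in $4q^2\mathbb Z_p$ and satisfies $XA'=A'X^T$. So the binomial series $P_1=(1+X)^{1/2}$ converges, and
$$P_1\equiv1\pmod{q^2},\qquad P_1A'P_1^T=P_1^2A'=A. \tag{3}$$
Since $P_1$ induces $\iota^{-1}$, the map $\iota$ is an isometry.

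(ii) *Step 1: an integral isometry.* Every isometry of discriminant forms lifts to an isometry of lattices after adding unimodular summands ([Du, proof of Theorem 4.1]; see [DM, §3]). The summands can be taken diagonal with entries $\pm1$. Our ranks and signatures agree, so the same summand is added on both sides.

Add the corresponding unknots to $L$ and $L'$, enough to make $A$ indefinite of rank at least 3. Extend $P_1$ by the identity. We obtain $P_0\in\mathrm{GL}_n(\mathbb Z)$ with $P_0A'P_0^T=A$ that carries the marking of $M'$ to that of $M$. Put
$$R=P_1P_0^{-1}.$$
Acting on row vectors, $R$ is an isometry of $\Lambda=(\mathbb Z_p^n,A)$. It acts trivially on $\Lambda^*/\Lambda$, where $\Lambda^*$ is the dual lattice.

*Step 2: the spinor norm.* Let
$$\chi=(\det,\ \text{spinor norm}),$$
with values in $\{\pm1\}\times\mathbb Q_p^\times/\mathbb Q_p^{\times2}$. Reflection in a vector of norm $u$ has $\chi=(-1,u)$. We claim that $\chi(R)$ is a product of elements $(-1,u)$, where each $u$ is a positive integer prime to $p$, or $u=p=2$.

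For $p=2$ these elements generate the whole target. For odd $p$, put $\Lambda_1=\Lambda\cap p\Lambda^*$. The quotient $\Lambda/\Lambda_1$ is a nondegenerate quadratic space over $\mathbb F_p$, so $R$ acts on it as a product of reflections. Lift these to reflections of $\Lambda$ in vectors of unit norm. The lifts act trivially on $\Lambda^*/\Lambda$.

Dividing $R$ by their product gives an isometry $R'$ that is trivial on $\Lambda/\Lambda_1$ and on $\Lambda_1/p\Lambda\subset p\Lambda^*/p\Lambda$. Thus $R'$ is unipotent modulo $p$, and $R'^{p^j}\to1$. Since $\chi$ is continuous with values in a finite 2-group, $\chi(R')=1$. The claim follows.

*Step 3: arranging $\chi(R)=1$.* Given $u>0$ prime to $p$, choose $b\equiv0\pmod N$ with $b\equiv1\pmod u$. Let $J$ be the $(2,2b)$ torus link, framed and oriented to have linking matrix
$$E=\begin{pmatrix}u&b\\ b&(b^2-1)/u\end{pmatrix}.$$
It presents an integral homology sphere. Let $J'$ be $J$ with its first component reversed. Its linking matrix is $DED$, where $D=\operatorname{diag}(-1,1)$. Both links are related by an $N$-move to the same framed unlink.

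Add $J$ to $L$ and $J'$ to $L'$ as split sublinks. Let $\rho$ be the reflection of $(\mathbb Z_p^2,E)$ in the first basis vector, so that $\rho\equiv D\pmod N$. Extend $P_0$ by $D$ and $P_1$ by $\rho D$. Then (3) still holds, and $\chi(R)$ is multiplied by $(-1,u)$.

For $u=p=2$, add two $+1$-framed unknots to both links. Extend $P_0$ by their transposition and $P_1$ by the identity. This multiplies $\chi(R)$ by $(-1,2)$.

These operations add the same integral homology sphere to $M$ and $M'$. By (2), we may therefore assume $\chi(R)=1$.

*Step 4: approximation.* We use strong approximation [OM, 104:4]. For an indefinite integral form of rank at least 3, it says that local integral isometries with trivial determinant and spinor norm, given at finitely many primes, can be approximated simultaneously by an integral isometry.

So there is an integral isometry $R_0$ of $A$ with $R_0\equiv R\pmod{q^2}$ and $R_0\equiv1$ modulo the prime-to-$p$ part of $h$. It acts trivially on $\operatorname{coker}A$. Hence $P=R_0P_0$ matches the markings and satisfies
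$$PA'P^T=A,\qquad P\equiv1\pmod{q^2}.$$
In particular $\det P=1$.

Cut $L$ open to a string link $\sigma$. Performing the $N$-moves away from the cutting disc gives a string link $\sigma'$ with closure $L'$. By Lemma 4.1(i), $\sigma=\sigma'$ in $W$. By Lemma 4.1(ii), we can apply handle slides with matrix $P$ to $\sigma'$ while keeping its class in $W$. The linking matrices and the markings now agree, so Lemma 4.1(iii) applies. ∎

## 5. The Casson–Walker invariant controls the signature

**Proposition 5.1.** *If $M,M'$ satisfy condition (c) of Theorem A, they have markings for which $M\sim_{p,d}M'$ for all $p$ and $d$.*

*Proof.* The congruences give $H_1(M;\mathbb Z/N)\cong H_1(M';\mathbb Z/N)$ for all prime powers $N$. So the integral homology groups have the same order $h$. By Proposition 4.2(i), the linking forms are isometric. Fix a marking of $M$ and a prime $p$.

For now assume only that the linking forms are isometric and that $M\equiv_NM'$ for all powers $N$ of $p$. For each large $N$, choose links realizing the congruence. Let $A,A'$ be their matrices, let $\iota_N$ be the isometry of Proposition 4.2(i), and put
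$$\delta_N=\operatorname{sign}A'-\operatorname{sign}A.$$
Set $r=2$ if $p$ is odd and $r=4$ if $p=2$.

*Step 1: $2r$ divides $\delta_N$.* For $N>2h$, the congruence of determinants forces $\det A=\det A'$. Hence $4\mid\delta_N$.

Suppose $p=2$. The forms are equivalent over $\mathbb Z_2$ by (3). They are equivalent over $\mathbb Z_\ell$ for every odd prime $\ell$, since they have the same rank, determinant and linking form. By Hilbert reciprocity their real Hasse invariants agree. Their numbers of negative eigenvalues therefore agree modulo 4, and $8\mid\delta_N$.

Write $\delta_N=2r\,t_N$.

*Step 2: correcting the signature.* In $\mathbb Z_p$, the number $-1$ is a sum of $r$ squares. Complex or quaternionic multiplication therefore gives an $r\times r$ matrix $Q$ over $\mathbb Z_p$ with $QQ^T=-1$. After changing the sign of a row if necessary, $\det Q=1$.

Lift $Q$ modulo $N$ to $\tilde Q\in\mathrm{SL}_r(\mathbb Z)$. The matrix $-\tilde Q\tilde Q^T$ is unimodular, negative definite and congruent to $1$ modulo $N$. Starting from the $+1$-framed $r$-component unlink, we can reach a link with this matrix by $N$-moves. Let $\Sigma_N$ be the integral homology sphere it presents. We choose $\Sigma_N$ independently of $M$ and $M'$.

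This sequence of moves changes the signature by $-2r$, and its mirror image changes it by $2r$. Add $|t_N|$ split copies of the appropriate sequence and apply Proposition 4.2. For each $d$ and all large $N$, we get
$$M\sim_{p,d}M'\#\Sigma_N^{t_N}. \tag{4}$$
This holds for every marking of $M'$ whose $p$-primary part is given by $\iota_N$.

*Step 3: $t_N\to0$ in $\mathbb Z_p$.* Put $w=12h\lambda$. Each binomial coefficient $\binom w{p^i}$ is an integer-valued finite type invariant. The reductions modulo $p$ of those with $i<j$ determine $w$ modulo $p^j$. So (4) implies
$$t_N\,\lambda(\Sigma_N)\longrightarrow\lambda(M)-\lambda(M')\quad\text{in }\mathbb Q_p. \tag{5}$$

First apply (5) to the pair $L(\ell,1)$, $L(\ell,-1)$, where $\ell\in\{5,13\}$ and $\ell\ne p$. Their linking forms are isometric because $-1$ is a square modulo $\ell$. They are congruent modulo every power of $p$ by Corollary 3.3. Their Casson–Walker invariants differ, since $s(1,\ell)\neq0$. As the multipliers in (5) are integers, $|\lambda(\Sigma_N)|_p$ is bounded away from zero for large $N$.

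Now apply (5) to the given pair, for which $\lambda(M)=\lambda(M')$. It follows that $t_N\to0$ in $\mathbb Z_p$.

*Conclusion.* By (1), for fixed $d$ and large $N$ we may delete $\Sigma_N^{t_N}$ from (4). There are finitely many isometries of the $p$-primary parts, so one of them equals $\iota_N$ for infinitely many $N$. Choose such an isometry for each $p$. Their direct sum gives the required marking of $M'$. ∎

## 6. From invariants to $Y_k$-equivalence

**Proposition 6.1.** *If two marked QHSs satisfy $M\sim_{p,d}M'$ for all $p$ and $d$, they are $Y_\infty$-equivalent.*

A *Y-link* is a finite union of disjoint Y-graphs. Let $\approx$ be the equivalence relation on Y-links in $M$ generated by isotopy and the following rule: $\Gamma\approx\Gamma'$ if both lie in a handlebody $V\subset M$ and $V_\Gamma\cong V_{\Gamma'}$ relative to the boundary.

**Lemma 6.2.** *If $M$ is a marked QHS and $M_\Gamma\cong M_{\Gamma'}$ as marked manifolds, then $\Gamma\approx\Gamma'$.*

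*Proof.* *Step 1: reduction to Torelli elements.* Let $M=V_-\cup_SV_+$ be a Heegaard splitting. For a Torelli element $f$ of $S$, choose a Y-link $\Gamma_f$ in a collar of $S$ whose surgery is the mapping cylinder of $f$. Thus $M_{\Gamma_f}=V_-\cup_fV_+$.

The class of $\Gamma_f$ under $\approx$ is well defined. It is unchanged under $f\mapsto f_+ff_-$, where $f_\pm$ are Torelli elements extending over $V_\pm$. It is also unchanged by stabilization: represent $f$ by a map fixing a disc, choose $\Gamma_f$ over the complement of that disc, and stabilize inside the disc.

Enlarge a regular neighbourhood of $\Gamma\sqcup\Gamma'$ by 1-handles to a Heegaard handlebody. By (F1), we then have $\Gamma\approx\Gamma_f$ and $\Gamma'\approx\Gamma_{f'}$ for Torelli elements $f,f'$ of one Heegaard surface $S$.

By the Reidemeister–Singer theorem, after stabilization the marked diffeomorphism can be isotoped to respect the splittings. Then
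$$f'=bfa^{-1},$$
where $a$ extends over $V_-$ and $b$ extends over $V_+$. The maps $a$ and $b$ have the same action on $H_1(S)$. This action preserves both Lagrangians $\ker(H_1S\to H_1V_\pm)$ and induces the identity on $H_1(M)$.

*Step 2: realizing this action by an isotopy.* We show that, after further stabilization, this action is induced by a diffeomorphism $g$ of $M$ that preserves $V_\pm$ and is a product of diffeomorphisms supported in balls.

Put $F=H_1(V_-)$ and $F_+=\ker(F\to H_1M)$. The lattice $F_+$ is spanned by the meridians of $V_+$. Since $M$ is a QHS, the two Lagrangians are complementary over $\mathbb Q$. A symplectic automorphism preserving both is therefore determined by its action on $F$. In our case that action is
$$\alpha=1+\theta,\qquad\theta(F)\subset F_+.$$

Stabilize $\operatorname{rank}F$ times. To do so, choose representatives of $a,b,f$ fixing a disc, represent $f'$ by $bfa^{-1}$, and extend by the identity. Then $F$ becomes $F\oplus F_0$ with $F_0\cong F$. We must realize $\operatorname{diag}(\alpha,1)$.

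Let $d_\pm$ be disjoint curves on $S$ bounding discs in $V_\pm$, and let $d$ be a band sum of them. Consider the *eyeglass twist* $T_dT_{d_-}^{-1}T_{d_+}^{-1}$ of [FS]. It extends over each handlebody as the product of a disc twist and an annulus twist. The extension is supported in a ball, namely a neighbourhood of the two discs and the band. It acts on the homology of $V_-$ by
$$x\mapsto x\pm\langle d_-,x\rangle d_+.$$

Taking one curve from the old handles and the other from the new handles, we generate all matrices
$$\begin{pmatrix}1&0\\ \phi&1\end{pmatrix},\qquad\begin{pmatrix}1&\eta\\0&1\end{pmatrix},\qquad \phi:F\to F_0,\quad\eta:F_0\to F_+.$$
Taking the curves from two different new handles generates $\mathrm{SL}(F_0)$. A half-turn of one new handle, also supported in a ball, then gives $\mathrm{GL}(F_0)$. Identifying $F_0$ with $F$, we have
$$\begin{pmatrix}1&0\\-\alpha^{-1}&1\end{pmatrix}\begin{pmatrix}1&\theta\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-\alpha^{-1}\theta\\0&1\end{pmatrix}=\begin{pmatrix}\alpha&0\\0&\alpha^{-1}\end{pmatrix}.$$
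Correcting by an element of $\mathrm{GL}(F_0)$ produces $g$.

*Step 3: conclusion.* We have
$$f'=(bg^{-1})(gfg^{-1})(ga^{-1}).$$
The outer factors are Torelli elements extending over $V_+$ and $V_-$ respectively. Hence $\Gamma_{f'}\approx\Gamma_{gfg^{-1}}\approx g(\Gamma_f)$. Finally, $g(\Gamma_f)$ is isotopic to $\Gamma_f$, because a Y-link can be isotoped off any ball. ∎

**Proof of Proposition 6.1.** The indicator function of a marked $Y_1$-class has degree zero. So $M'=M_\Gamma$, as a marked manifold, for some Y-link $\Gamma$.

Fix $k$ and a splitting $M=V_-\cup(S\times[0,1])\cup V_+$. Put $G=\mathcal C(S)/Y_k$. This group acts by gluing on $Y_k$-classes of manifolds with boundary $S$. Let $G_\pm$ be the stabilizers of the classes of $V_\pm$.

Given a Y-link in $M$, isotope it into $S\times[0,1]$ and take the class of the resulting homology cylinder in
$$G_-\backslash G/G_+.$$
This class is independent of the isotopy. Indeed, a generic isotopy crosses the spines of $V_-$ and $V_+$ at distinct times. It therefore splits into isotopies that each avoid one of the two handlebodies. These change the element of $G$ by a left factor in $G_-$ or a right factor in $G_+$.

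The class is invariant under $\approx$, because any handlebody in $M$ can be isotoped into $S\times[0,1]$. By Lemma 6.2, it defines an invariant $\mathcal D$ on the marked $Y_1$-class of $M$. If $\mathcal D(M')=G_-G_+$, then $M'$ is $Y_k$-equivalent to $M$.

Suppose instead that $\mathcal D(M')\ne G_-G_+$. Products of two subgroups of a polycyclic group are closed in the profinite topology [LW]. So the inequality persists in some finite quotient of $G$. That quotient is nilpotent, so it and its subgroups are the direct products of their Sylow subgroups. The inequality therefore persists in a finite $p$-group quotient $\bar G$, for some $p$.

Define $v(X)\in\mathbb F_p$ to be $1$ if $\mathcal D(X)$ maps to the trivial double coset of $\bar G$, and $0$ otherwise. Extend $v$ by zero to the other $Y_1$-classes. Then $v(M)=1$ and $v(M')=0$.

It remains to check that $v$ has finite type. Any $r$ disjoint Y-graphs in $V_-\cup x\cup V_+$ can be pushed into the homology cylinder $x$. Consider the image of their alternating sum in $\mathbb F_p[\bar G]$. In the products of (F2), a factor with $k_i\ge k$ maps to zero, and every other factor maps into the augmentation ideal $I$. So the image lies in $I^{\lceil r/k\rceil}$.

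Since $\bar G$ is a finite $p$-group, $I$ is nilpotent. The image thus vanishes for large $r$. So $v$ has finite type, which contradicts the hypothesis. ∎

## 7. Proof of Theorem A

Propositions 5.1 and 6.1 give (c)⇒(a), and (F1) gives (a)⇒(b).

**(b)⇒(a).** The invariants of degree zero show that the linking forms are isometric. Fix a marking $\mu$ of $M$ and a prime $p$. We claim that some marking $\mu_p'$ of $M'$ satisfies $(M,\mu)\sim_{p,d}(M',\mu'_p)$ for all $d$.

Suppose not. There are finitely many markings, so a product of suitable invariants gives an $\mathbb F_p$-valued finite type invariant $v$ that equals $1$ on $(M,\mu)$ and $0$ on every marking of $M'$. Consider
$$X\mapsto\prod_\nu\big(1-v(X,\nu)\big),$$
where $\nu$ runs over the markings of $X$. This is a finite type invariant of unmarked manifolds. It is $0$ on $M$ and $1$ on $M'$, contradicting (b).

Let $\mu'$ be the marking whose $p$-primary part is that of $\mu_p'$, for every $p$. Proposition 4.2 with $L=L'$ gives $(M',\mu')\sim_{p,d}(M',\mu'_p)$. Proposition 6.1 now applies to $(M,\mu)$ and $(M',\mu')$.

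**(a)⇒(c).** The Casson–Walker invariants agree by (F4). By Lemma 3.1, it suffices to show that surgery on a tree clasper with $N$ nodes preserves the congruence class modulo $N$.

Place the clasper in the complement of a surgery link. For each leaf, add a cancelling pair to the link: a framed parallel copy $\ell$ of the leaf, and a $0$-framed meridian $m$ of $\ell$. Sliding the leaf over $\ell$ turns it into a $0$-framed meridian of $m$.

The clasper surgery is now a $C_{N+1}$-move on the enlarged link. By (F3), it is realized by inserting elements of $\gamma_{N+1}$ of pure braid groups. These insertions preserve the linking matrix and are $N$-moves. ∎

## 8. Lens spaces and Seifert manifolds

**Proof of Theorem C.** Assume the stated conditions, and let $N$ be a power of $p$. Since $L(n,b)\cong L(n,b^{-1})$, we may assume for this prime that $a\equiv b\pmod{\gcd(n,N)}$. Corollary 3.3 gives $L(n,a)\equiv_NL(n,b)$. The Casson–Walker invariants agree by (F4), so Theorem A applies.

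Conversely, suppose the lens spaces are $Y_\infty$-equivalent. Then $s(a,n)=s(b,n)$. For the congruences we use Reidemeister torsion; compare [M3].

For each $k$, (F1) shows that the two spaces differ by regluing a Heegaard splitting by an element $f$ of $\gamma_k$ of the Torelli group. Some isometry $\psi$ of their first homology groups arises in this way for infinitely many $k$.

Choose a basis $x_j$ for the fundamental group of one handlebody, and meridians $r_i$ with dual cores $y_i$ for the other. Arrange that $x_1$ and $y_1$ each generate $H_1$. Let $\omega$ be a nontrivial character of $H_1$ of $p$-power order, with image generated by $\zeta$. Up to a factor $\pm\zeta^t$, the torsion is [Tu]
$$\tau_\omega=\frac{\det\big(\omega(\partial r_i/\partial x_j)\big)_{i,j\ge2}}{(\omega(x_1)-1)(\omega(y_1)-1)}.$$

The map $f$ acts trivially on the surface group modulo $\gamma_{k+1}$. So the regluing preserves the denominator and changes the matrix entries by multiples of $(\zeta-1)^k$. Since $\zeta-1$ is not a unit in $\mathbb Z[\zeta]$, letting $k\to\infty$ shows that the two torsions correspond under $\psi$, up to $\pm\zeta^t$.

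For a lens space with cores $c_1,c_2$, we have $\tau_\omega^{-1}=(\omega(c_1)-1)(\omega(c_2)-1)$. Let $p^e\mid n$. Franz's independence lemma (see [Tu]) implies that the absolute values of these products, over all nontrivial characters of $H_1/p^eH_1$, determine the unordered pair of classes $\{\pm c_1,\pm c_2\}$ in that group. So $\psi$ matches the cores up to sign and order, modulo $p^e$.

The self-linking numbers of the cores of $L(n,a)$ are $a/n$ and $a^{-1}/n$, up to a universal sign. Moreover, $n\operatorname{lk}(c,c)$ modulo $p^e$ depends only on $\pm c$ modulo $p^eH_1$. Since $\psi$ is an isometry, $b\equiv a^{\pm1}\pmod{p^e}$. ∎

For squarefree $n$ the congruences are automatic. Indeed $12n\,s(a,n)\equiv a+a^{-1}\pmod n$, so equal Dedekind sums imply $(a-b)(ab-1)\equiv0\pmod n$. Thus, among lens spaces of a given squarefree order, the Casson–Walker invariant determines every finite type invariant.

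We turn to Seifert manifolds. For reduced fractions $r_i=\beta_i/\alpha_i$ with $\alpha_i>0$, let $M(r_1,\dots,r_m)$ be the Seifert manifold over $S^2$ with filling vectors $(\alpha_i,\beta_i)$. It is unchanged by permuting the $r_i$, or by adding to them integers with sum zero. It is a QHS when $\sum r_i\ne0$.

**Proposition 8.1.** *Let $r_i=\beta_i/\alpha_i$ and $r_i'=\beta'_i/\alpha_i$ satisfy*
$$\sum r_i=\sum r_i'\ne0,\qquad\sum s(\beta_i,\alpha_i)=\sum s(\beta'_i,\alpha_i).$$
*Suppose that for each prime $p$ there is a permutation $\pi$ with $\alpha_{\pi(i)}=\alpha_i$ and $r'_{\pi(i)}-r_i\in\mathbb Z_p$ for all $i$. Then the two Seifert manifolds are $Y_\infty$-equivalent.*

*Proof.* Lescop's formula [L1, §6.1] expresses $\lambda$ in terms of the $\alpha_i$, the sum $\sum r_i$ and the sum $\sum s(\beta_i,\alpha_i)$. So the Casson–Walker invariants agree.

Given a power $N$ of $p$, choose integers $t_i$ with sum zero such that $t_i\equiv r'_{\pi(i)}-r_i\pmod{N\mathbb Z_p}$. Then
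$$(\alpha_i,\ \beta_i+t_i\alpha_i)\equiv(\alpha_i,\ \beta'_{\pi(i)})\pmod N.$$
Apply Corollary 3.3 to each filling, and then Theorem A. ∎

**Proof of Theorem D.** (i) Let $n$ be a product of $t\ge2$ distinct odd primes. Consider
$$M(a/n,\,-a/n,\,1/2),\qquad a^2\equiv1\pmod n.$$
Any two of these satisfy Proposition 8.1. At each prime, use either the identity or the transposition of the first two fibres.

The base orbifold is hyperbolic. Such Seifert manifolds are aspherical, and their fundamental groups determine their Seifert invariants up to orientation [Or]. Hence the $2^{t-1}$ choices of $\pm a$ give pairwise non-isomorphic groups.

(ii) Take
$$M_1=M\Big(-\frac{37}{65},\frac{36}{65},\frac1{10}\Big),\qquad M_2=M\Big(-\frac{42}{65},\frac{41}{65},\frac1{10}\Big).$$
For $p\ne13$ use the identity permutation; the nonzero differences are $\pm1/13$. For $p=13$ transpose the first two fibres; the nonzero differences are $\pm6/5$. Dedekind reciprocity gives
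$$s(-37,65)+s(36,65)=\frac{30-14}{65}=\frac{25-9}{65}=s(-42,65)+s(41,65).$$
So $M_1$ and $M_2$ are $Y_\infty$-equivalent.

We use the criterion of Jankins–Neumann and Naimi (see [LS]). For $1>u_1\ge u_2\ge u_3>0$, the manifold $M(u_1,u_2-1,u_3)$ has a horizontal foliation exactly when there are coprime integers $0<c<m$ with
$$u_2<c/m<1-u_1,\qquad u_3<1/m.$$
For Seifert QHSs over $S^2$, having a horizontal foliation is equivalent to each of the following: not being an L-space, having a coorientable taut foliation, and having a nontrivial left-orderable fundamental group [LS, BRW].

For $M_1$ we may take $c/m=4/9$, since $28/65<4/9<29/65$. For $M_2$ we would need $m\le9$ and
$$\frac13<\frac{23}{65}<\frac cm<\frac{24}{65}<\frac38.$$
Every fraction strictly between the Farey neighbours $1/3$ and $3/8$ has denominator at least $11$. So $M_1$ has a horizontal foliation and $M_2$ does not. ∎
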